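\documentclass[leqno,12pt]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\title[Schur's problem for surfaces]{Permutation polynomials on $\F_{Q^2}$ and Schur's problem for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a two-variable analogue of Schur's conjecture. There is an absolute constant $C$ such that, in characteristic zero, every indecomposable exceptional map between rational surfaces comes from an isogeny of tori or abelian varieties, unless its degree is a power of an integer at most $C$. This gives a structure theorem for all permutation polynomials $F(x,x^Q)$ of $\F_{Q^2}$ whose characteristic is large compared with the degree of $F$.
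\end{abstract}

\maketitle

\section{Introduction}

A \emph{permutation polynomial} of a finite field is a polynomial which maps the field bijectively to itself. Zieve \cite{Z} used R\'edei functions on the $(Q+1)$-th roots of unity to construct permutation polynomials of $\F_{Q^2}$, and many further families have been found since; see \cite{DZ} and its references. These polynomials typically have the form $F(x,x^Q)$, where $F$ has small degree. We ask what mechanisms can make such a polynomial a permutation.

For polynomials of small degree in $x$ alone, this is Schur's problem. Fried \cite{F} showed that in large characteristic the only examples are compositions of linear, power and Dickson polynomials. Guralnick, M\"uller and Saxl \cite{GMS} treated rational functions: outside finitely many degrees, the indecomposable examples come from isogenies of one-dimensional algebraic groups. These results do not apply to $F(x,x^Q)$, whose degree is too large. However, a basis of $\F_{Q^2}$ over $\F_Q$ turns $F(x,x^Q)$ into a polynomial self-map of the plane over $\F_Q$ with coordinates of degree at most $\deg F$. So our question is Schur's problem in two variables.

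Let $\phi\colon Y\dashrightarrow X$ be a dominant separable rational map of geometrically integral surfaces over a field $k$. Its \emph{degree} is $n:=[k(Y):k(X)]$. Let $\Omega$ be the Galois closure of $k(Y)/k(X)$, put $A:=\Gal(\Omega/k(X))$, and let $G\trianglelefteq A$ be the subgroup fixing the algebraic closure of $k$ in $\Omega$. These are the arithmetic and geometric monodromy groups, and both are transitive of degree $n$. We call $\phi$ \emph{indecomposable} if $n>1$ and $A$ is primitive. We call $\phi$ \emph{exceptional} if some coset of $G$ in $A$ consists of elements with exactly one fixed point. This is the arithmetic exceptionality of \cite{GMS}; see \cite{GTZ} for its relation to bijections on rational points.

An \emph{isogeny quotient} of dimension $s$ over an algebraically closed field is a map birationally equivalent to
\[
T/H\longrightarrow T/(N\rtimes H).
\]
Here $T$ is a torus or abelian variety of dimension $s$, and $N\rtimes H$ is a finite group of automorphisms of the variety $T$ in which $N$ consists of translations. The indecomposable isogeny quotients $\PP^1\to\PP^1$ are power maps, Dickson polynomials and maps induced by elliptic isogenies. R\'edei functions are twists of power maps. We call $\phi$ \emph{standard} if it has one of the following types.
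\begin{enumerate}
\item[(I)] It is birationally the pullback, along a dominant map from $X$ to a curve $B$, of a cover $B'\to B$ of genus-zero curves which is an isogeny quotient over $\bar k$.
\item[(II)] For some dominant map from $X$ to a curve $B$, the map between the geometric generic fibres of $Y$ and $X$ over $B$ is an isogeny quotient of dimension one.
\item[(III)] Over $\bar k$ it is an isogeny quotient of dimension two.
\end{enumerate}
In (I) and (II) the curves and the maps to $B$ are defined over $k$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\phi$ be an indecomposable exceptional map of degree $n$ between geometrically rational surfaces over a field of characteristic zero. If $n$ is not a power of an integer at most $C$, then $\phi$ is standard, and $n\in\{\ell,\ell^2,\ell^4\}$ for a prime $\ell$.
\end{thm}

No assumption is made on the base points of $\phi$ or on the singularities of its branch curve. The geometric content of the theorem is the following result, which has no arithmetic hypothesis.

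\begin{thm}\label{geom}
There is an absolute constant $\epsilon>0$ with the following property. Let a finite group $G$ act faithfully on a surface $Z$ of general type over an algebraically closed field of characteristic zero, with $Z/G$ rational. Let $H$ be a subgroup of index $n$ such that each nonidentity element of $G$ fixes at most $\epsilon n$ points of $G/H$. Then $Z/H$ is of general type.
\end{thm}

In the following corollaries $C$ is the constant of Theorem~\ref{main}. In particular it does not depend on $d$.

\begin{cor}\label{pp}
For each $d$ there is a number $p_0$ as follows. Let $Q$ be a power of a prime $p>p_0$, let $F\in\F_{Q^2}[x,y]$ have degree at most $d$, and suppose that $F(x,x^Q)$ permutes\/ $\F_{Q^2}$. Then the associated self-map of the plane is a composition of dominant rational maps of surfaces over\/ $\F_Q$, each of which is standard or has degree a power of an integer at most $C$.
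\end{cor}

Thus, if the degree of this self-map has no prime factor at most $C$, then it is composed entirely of standard and birational maps. The next result is closer to Schur's own formulation.

\begin{cor}\label{schur}
A pair of polynomials in $\Z[x,y]$ which permutes\/ $\F_p^2$ for infinitely many primes $p$ has a factorization over\/ $\Q$ of the kind described in Corollary~\ref{pp}.
\end{cor}

\begin{cor}\label{prime}
If the map in Theorem~\ref{main} has prime degree $\ell>C$, then $G\cong\Z/\ell\rtimes\Z/r$ with $r\in\{1,2,3,4,5,6,8,10,12\}$.
\end{cor}

The results have limits. Some degrees must be excluded from Theorem~\ref{main}, but we do not know whether excluding finitely many is enough, and we have not computed $C$. Also, Corollary~\ref{pp} is a birational statement: it does not decide which compositions are polynomial, or bijective on the curves where a factor degenerates.

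Schur's problem in several variables was raised by Lidl and Wells \cite{LW}, who constructed multivariate Dickson polynomials. K\"u\c{c}\"uksakall\i\ \cite{K} found further two-variable examples from the root systems $B_2$ and $G_2$. In two variables all of these have type (III). Earlier classifications over $\F_{Q^2}$, such as \cite{DZ}, prescribe the shape of the polynomial, and the recent classification of exceptional polynomials \cite{Fan} concerns one variable.

For curves, the analogue of Theorem~\ref{geom} follows by inserting fixed point ratios into the Riemann--Hurwitz formula, as in \cite{GT}. This does not carry over to surfaces, since the preimage of a line under a rational self-map of $\PP^2$ can have arbitrarily large genus even when $n$ is fixed. Instead we find a model on which the complexity of the branch curve is at most a constant times the volume of the associated orbifold. Bounding a divisor by an adjoint volume is an idea of Hacon, McKernan and Xu \cite{HMX1}. What matters here is that, for rational surfaces, a linear bound survives resolution of the branch curve.

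Section~2 contains the proof of Theorem~\ref{geom}, and Section~3 that of Theorem~\ref{main}. The corollaries are derived in Section~4, and Section~5 discusses examples.

\section{Proof of Theorem~\ref{geom}}

In this section all surfaces are projective over an algebraically closed field of characteristic zero. We write $a\ll b$ if $a\le cb$ for an absolute constant $c$, and ``snc'' means simple normal crossings. A big $\Q$-divisor $R$ on a smooth surface has a Zariski decomposition $R=P+\Xi$, with $P$ nef, $\Xi$ effective and $P\cdot\Xi=0$. Its volume is $\vol(R)=P^2\ge R^2$.

We use the following known result. Its first assertion is in \cite{AM} and \cite[Lemma~7.3]{HMX2}. The second is \cite[Thm.~1.3]{HMX2}, applied to the coefficient set $\{\gamma(1-1/e):e\ge1\}$, which satisfies the descending chain condition.

\begin{lemma}\label{hmx}
There are a rational number $\beta\in(0,1)$ and an integer $m>0$ such that the following holds with $\gamma:=(1+\beta)/2$. Let $\Delta$ be a divisor with snc support on a smooth surface $X$, with coefficients of the form $1-1/e$ for positive integers $e$. If $K_X+\Delta$ is big, then $K_X+\beta\Delta$ is big, and $|\lfloor m(K_X+\gamma\Delta)\rfloor|$ defines a birational map onto its image.
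\end{lemma}

For an snc curve $D$ with components $\Gamma$, define its \emph{complexity} by
\[
c(D):=\#\{\text{nodes of }D\}+\sum_{\Gamma}\max(0,-\Gamma^2).
\]

\begin{lemma}\label{complexity}
Let $D_0$ be a reduced curve on a smooth rational surface $X_0$. Let $M$ be a nef and big integral divisor which has positive degree on every $(-1)$-curve. Then there is a sequence of blow-ups $X'\to X_0$ over points of $D_0$ such that the reduced total transform $D'$ of $D_0$ is snc, the strict transform $S$ is smooth, and
\[
c(D')\ll\vol(K_{X'}+S+5M).
\]
\end{lemma}

\begin{proof}
We suppress pullbacks of nef divisors from the notation. Each $K_{X_0}$-negative extremal ray is spanned by a curve $\Gamma$ with $-K_{X_0}\cdot\Gamma\le3$ which is either a $(-1)$-curve or nef. In both cases $M\cdot\Gamma\ge1$. By the cone theorem, $M':=K_{X_0}+3M$ is nef.

Blow up singular points of $D_0$ and of its strict transforms until the strict transform $S$ is smooth. In particular the components of $S$ are then disjoint. Let $m_i\ge2$ be the multiplicities at the centres, and $E_i$ the total transforms of the exceptional curves. On the resulting surface put
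\[
R:=K+S+5M=M'+2M+\sum_iE_i+S,\qquad w:=\vol(R).
\]
Then $w\ge(M'+2M)^2\ge4M'\cdot M+4$. Hence the Picard number $\rho$ of $X_0$ satisfies
\[
\rho=10-(M'-3M)^2\le10+6M'\cdot M\le\tfrac52w.
\]

Let $s$ be the number of components of $S$. For each of them, adjunction gives $R\cdot\Gamma=2g(\Gamma)-2+5M\cdot\Gamma$. This is positive if $M\cdot\Gamma>0$, and is always at least $-2$. By the Hodge index theorem on $X_0$, at most $\rho$ components have $M\cdot\Gamma=0$. Thus $R\cdot S\ge s-3\rho$. Since $R\cdot E_i=m_i-1$, we obtain
\[
w\ge R^2=R\cdot(M'+2M)+\sum_i(m_i-1)+R\cdot S
\ge M'\cdot S+\tfrac12\sum_im_i+s-3\rho.
\]
So each of $M'\cdot S$, $\sum m_i$ and $s$ is $\ll w$. By adjunction again,
\[
\sum_{\Gamma\subset S}\max(0,-\Gamma^2)
\le\sum_{\Gamma\subset S}\Bigl(2+M'\cdot\Gamma+\sum_iE_i\cdot\Gamma\Bigr)
=2s+M'\cdot S+\sum_im_i\ll w.
\]

The reduced exceptional curve is snc, and its intersection number with $S$ is at most $\sum m_i$. At a point where this intersection has multiplicity $j\ge2$, at most $j$ further blow-ups make the union snc. This produces $X'$ after $\ll w$ blow-ups in all. Each blow-up creates one $(-1)$-curve and lowers by one the self-intersections of at most two earlier exceptional curves. Each further blow-up also lowers by one the self-intersection of one component of $S$. Finally, a node of $D'$ is either a node of the exceptional forest or one of the at most $\sum m_i$ points where $S$ meets it. Hence $c(D')\ll w$.

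Since $S$ is smooth, a further blow-up changes the pullback of $R$ by an effective exceptional divisor. So the volume on $X'$ is still $w$.
\end{proof}

Now let $Z$ and $G$ be as in Theorem~\ref{geom}. For a divisorial valuation $v$ of the function field of $Z/G$, let $e(v)$ be its ramification index in the function field of $Z$. On each smooth model $X$ of $Z/G$ put
\[
\Delta_X:=\sum_{\Gamma\subset X}\bigl(1-1/e(\Gamma)\bigr)\Gamma .
\]
Its support is the branch curve. The divisor $K_X+\Delta_X$ is big, because it pulls back to the canonical divisor of a normal model of $Z$.

Fix an integer $j_0\ge1/(1-\gamma)$. Suppose that $X'$ is a smooth model whose branch curve lies in an snc curve $D'$. Blow up all nodes of $D'$, then all nodes of its reduced total transform, and so on for $j_0$ rounds. We call the resulting surface $X$, with the reduced total transform $D$ of $D'$, a \emph{prepared model}. Each round multiplies the complexity by at most $5$, so $c(D)\ll c(D')$.

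\begin{lemma}\label{disc}
Let $X$ be a prepared model. Write the positive part of $K_X+\gamma\Delta_X$ as $P=K_X+\Theta$, where $\Theta=\gamma\Delta_X-\Xi$, and let $a(v)$ be the log discrepancy of $v$ with respect to $(X,\Theta)$. Then $a(v)\ge1$ whenever $v$ is exceptional over $X$. Moreover, every $v$ satisfies
\begin{equation}\label{abound}
a(v)\ge1-\gamma\bigl(1-1/e(v)\bigr)\ge\max\bigl(1/e(v),\,1-\gamma\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu\colon X\to X'$ be the given morphism. Since $P$ is nef, the negativity lemma gives
\[
P\le\nu^*\nu_*P\le\nu^*(K_{X'}+\gamma D').
\]
So $a(v)$ is at least the log discrepancy of $v$ for $(X',\gamma D')$. If $v$ is exceptional over $X'$ and the latter number is less than $1$, then $v$ is a monomial valuation at a node of $D'$ whose coprime weights $b,b'$ satisfy $(1-\gamma)(b+b')<1$. Such a valuation appears as a curve within $b+b'-1$ rounds, so it is not exceptional over $X$. This proves the first assertion. For curves on $X$, \eqref{abound} follows from $\Theta\le\gamma\Delta_X$.
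\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
We first choose a model. On any prepared model $X_1$, let $\mathcal W$ be the space of $m$-canonical forms $\omega$ with $\operatorname{div}(\omega)+m\gamma\Delta_{X_1}\ge0$. By Lemma~\ref{hmx} it defines a birational map. Each of these effective divisors contains $m\Xi$, so $\operatorname{div}(\omega)+m\Theta\ge0$. By \eqref{abound}, $\omega$ has a pole of order at most $m\gamma(1-1/e(v))$ along every divisorial valuation $v$. Hence $\mathcal W$ consists of sections of $\lfloor m(K_X+\gamma\Delta_X)\rfloor$ on \emph{every} smooth model $X$.

Take a smooth model on which $\mathcal W$ defines a morphism, and successively contract $(-1)$-curves which this morphism maps to points. Call the result $X_0$, and let $M$ be the pullback of a hyperplane. Apply Lemma~\ref{complexity} to the branch curve on $X_0$, and let $(X,D)$ be the prepared model obtained from $(X',D')$. From now on $\Delta=\Delta_X$, and $P$, $\Theta$, $a(v)$ refer to $X$.

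The strict transform $S$ on $X$ satisfies $S\le2\Delta$, and $\vol(K_X+S+5M)$ equals the corresponding volume on $X'$. By the choice of $\mathcal W$, the divisor $m(K_X+\gamma\Delta)-M$ is pseudo-effective. With $\lambda:=(2-\beta)/(\gamma-\beta)$, the divisor
\[
\lambda(K_X+\gamma\Delta)-(K_X+2\Delta)=(\lambda-1)(K_X+\beta\Delta)
\]
is big by Lemma~\ref{hmx}. Therefore
\begin{equation}\label{one}
c(D)\ll\vol(K_X+S+5M)\le(\lambda+5m)^2P^2\ll P^2.
\end{equation}
Also $P\cdot(K_X+\beta\Delta)\ge0$ and $P\cdot(K_X+\gamma\Delta)=P^2$, so
\begin{equation}\label{two}
P\cdot\Delta\le P^2/(\gamma-\beta).
\end{equation}

Let $f\colon Y\to X$ be the normalization of $X$ in the function field of $Z/H$. Its branch curve is snc, so locally $f$ is a finite toric map. Thus $Y$ has cyclic quotient singularities, and the components of $f^{-1}(\Gamma)$ are pairwise disjoint for each component $\Gamma$ of $\Delta$. Let $U_\Gamma$ be the part of $f^*\Gamma$, taken with its multiplicities, consisting of the components whose ramification index $e'$ satisfies
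\[
e'<e(\Gamma)\quad\text{and}\quad e'<1/(1-\gamma).
\]
Then $f_*U_\Gamma=u_\Gamma\Gamma$, where $u_\Gamma$ counts the points of $G/H$ lying in cycles of these lengths $e'$ under a generator $g$ of an inertia group over $\Gamma$. Such a point is fixed by $g^{e'}\ne1$. Hence $u_\Gamma\le\epsilon n/(1-\gamma)$.

Put $U:=\sum U_\Gamma$. Disjointness gives $U_\Gamma^2=U_\Gamma\cdot f^*\Gamma=u_\Gamma\Gamma^2$, and distinct $U_\Gamma$'s have nonnegative intersection. So \eqref{one} and \eqref{two} yield
\[
-U^2\ll\epsilon nP^2,\qquad f^*P\cdot U\ll\epsilon nP^2.
\]
Since $(f^*P)^2=nP^2>0$, a sufficiently small absolute $\epsilon$ makes both $(f^*P-U)^2$ and $(f^*P-U)\cdot f^*P$ positive. As $f^*P$ is nef, it follows that $f^*P-U$ is big.

Finally, let $\mu\colon Y'\to Y$ be a resolution. Consider a curve on $Y'$ whose valuation lies over $v$ with ramification index $e'$. Its coefficient in $K_{Y'}-\mu^*f^*(K_X+\Theta)$ is $e'a(v)-1$; see \cite[proof of Prop.~5.20]{KM}. By Lemma~\ref{disc} this number exceeds $-1$, and it is nonnegative unless the curve is the strict transform of a component of $U$. Hence $K_{Y'}\ge\mu^*(f^*P-U)$, so $K_{Y'}$ is big.
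\end{proof}

\section{Proof of Theorem~\ref{main}}

We first show that exceptional groups satisfy the hypothesis of Theorem~\ref{geom}. Write $\fpr(g)$ for the proportion of points fixed by a permutation $g$. For a permutation group $J$, write $\fpr(J)$ for the maximum of $\fpr(g)$ over $1\ne g\in J$. For a nonabelian simple group $S$, let $\iota(S)$ be the least index of a proper subgroup. It tends to infinity with $|S|$, since $|S|\le\iota(S)!$.

\begin{lemma}\label{simple}
Let $S$ be a nonabelian simple transitive permutation group, normalized by a permutation $y$ such that each element of $yS$ has exactly one fixed point. Then $\fpr(S)\to0$ as $|S|\to\infty$.
\end{lemma}

\begin{proof}
Pass to a system of blocks on which $\langle y,S\rangle$ acts primitively and nontrivially. This can only increase $\fpr(S)$. Each element of $yS$ fixes a block, and the average number of fixed blocks is one, so the hypothesis persists. The induced primitive group is almost simple with socle $S$, and its quotient by $S$ is cyclic.

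By \cite[Thm.~1.5 and Ch.~3]{GMS}, a sufficiently large $S$ in this situation is of Lie type over some $\F_q$, and either it has Lie rank one or its point stabilizer is a subfield subgroup. Gluck \cite{G} proved that $|\chi(g)|\ll q^{-1/2}\chi(1)$ for every nontrivial irreducible character $\chi$ of $S$ and every $g\ne1$. Thus $\fpr(S)\le1/\iota(S)+O(q^{-1/2})$, which settles the case $q\to\infty$.

If $q$ is bounded, then $S$ is a classical group of large rank, and its action on the cosets of a subfield subgroup is not a subspace action. For primitive non-subspace actions of almost simple classical groups, Liebeck and Shalev \cite{LS} proved that an element of prime order with $h$ conjugates has fixed point ratio less than $h^{-\delta}$, where $\delta>0$ is absolute. So $\fpr(S)\le\iota(S)^{-\delta}$.
\end{proof}

\begin{lemma}\label{groups}
For each $\epsilon>0$, all sufficiently large $C$ have the following property. Let $A$ be primitive on a set $\Sigma$ whose size $n$ is not a power of an integer at most $C$. Let $1\ne G\trianglelefteq A$, and suppose that each element of some coset $xG$ has exactly one fixed point. Then $\fpr(G)\le\epsilon$, and every minimal normal subgroup $N$ of $A$ contained in $G$ is a direct power of a simple group of order greater than $C$.
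\end{lemma}

\begin{proof}
The group $N$ is transitive. If it is abelian, then $n=|N|=\ell^t$ for a prime $\ell>C$, and $A$ acts by affine maps on $\F_\ell^t$. In this case $\fpr(G)\le1/\ell$.

Otherwise $N=S_1\times\dots\times S_t$, with all factors isomorphic to a nonabelian simple group $S$. Fix $\sigma\in\Sigma$, and let $R_i$ be the projection of $N_\sigma$ to $S_i$. The maximal subgroup $A_\sigma$ permutes the factors transitively and normalizes $\prod R_i$. Hence this product is $N$ or $N_\sigma$. In the first case $N_\sigma$ is a proper subdirect product, so it is isomorphic to a power of $S$, and each $S_i$ acts semiregularly. In the second case $\Sigma=\prod\Sigma_i$, where $\Sigma_i=S_i/R_i$. Either way $n$ is a power of a divisor of $|S|$, so $|S|>C$.

In the second case, let $u\in N$. The number of fixed points of $xu$ is a product over the cycles of $x$ on the factors: a cycle of length $j$ through $i$ contributes the number of fixed points of $(xu)^j$ on $\Sigma_i$. Every contribution must be one. As $u$ varies, $(xu)^j$ induces on $\Sigma_i$ all elements of a coset of $S_i$, so Lemma~\ref{simple} applies. Thus in both cases $\fpr(S_i)\to0$ as $C\to\infty$.

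To pass from $S_i$ to $G$, let $J$ be $N$ or some $S_i$. Suppose that $g$ normalizes but does not centralize $J$, and let $\Phi$ be its set of fixed points. Cauchy--Schwarz, applied over the orbits of $J$, gives
\[
\frac1{|J|}\sum_{u\in J}|\Phi\cap u\Phi|\ge\frac{|\Phi|^2}{n}.
\]
The element $g^{-1}ugu^{-1}$ of $J$ fixes $\Phi\cap u\Phi$ pointwise. It is trivial only if $u\in C_J(g)$, and $C_J(g)$ has index at least $\iota(S)$. Therefore
\[
\fpr(g)^2\le\fpr(J)+1/\iota(S).
\]
Applying this to each $1\ne g\in N$ and a suitable $S_i$ shows that $\fpr(N)\to0$. A nonidentity permutation centralizing the transitive group $N$ has no fixed point, so a second application, with $J=N$, shows that $\fpr(G)\to0$.
\end{proof}

For the rest of this section, $\phi$ is as in Theorem~\ref{main}. Put $K=k(X)$ and $L=k(Y)=\Omega^{A_\sigma}$. We take $\epsilon\le1/85$ in Theorem~\ref{geom}, and take $C\ge60$ large enough for Lemma~\ref{groups}. It will be enlarged finitely many times. By an \emph{invariant pencil} we mean an $A$-stable subfield $\Omega_0$ of $\Omega$, of transcendence degree one over $k$ and algebraically closed in $\Omega$, such that $\Omega/\Omega_0$ has genus at most one.

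\begin{lemma}\label{pencil}
If there is an invariant pencil, then $\phi$ has type {\rm(I)} or {\rm(II)}, and $n$ is a prime or the square of a prime.
\end{lemma}

\begin{proof}
Let $B$ be the curve with function field $E:=\Omega_0^A$. Let $A_0$ be the kernel of the action of $A$ on $\Omega_0$, so that $A_0\le G$.

Suppose that $A_0\ne1$. Then $A_0$ is transitive, so $L\cap\Omega_0=E$, and the generic fibres of $X$ and $Y$ over $B$ are geometrically integral. Over $\bar E$, the map between them has a Galois closure of genus at most one, with group $G_1:=A_0$.

Suppose instead that $A_0=1$. Let $B'$ have function field $\Omega_0^{A_\sigma}\subset L$. Then $B'$ has genus zero by L\"uroth's theorem, $\phi$ is the pullback of $B'\to B$, and this cover has geometric monodromy group $G_1:=G$. Let its branch cycles have orders $e_i$. By orbit counting, the $i$-th has at most $n/e_i+\epsilon n(1-1/e_i)$ cycles. Riemann--Hurwitz gives
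\[
2n-2\ge(1-\epsilon)\,n\sum_i(1-1/e_i).
\]
If the sum exceeded $2$, it would be at least $2+1/42$, contradicting $\epsilon\le1/85$. So again the Galois closure has genus at most one.

In both cases $G_1\trianglelefteq A$ acts faithfully on a curve of genus at most one. Choose a minimal normal subgroup $N$ of $A$ inside $G_1$, and apply Lemma~\ref{groups}. In genus zero, $|G_1|>60$, so $G_1$ is cyclic or dihedral and $N$ is cyclic of odd prime order $\ell$. Removing the two fixed points of $N$ leaves a $G_1$-stable torus on which $N$ acts by translations. In genus one, the translations have index at most $6$ in $G_1$, so they contain $N$, and $|N|\in\{\ell,\ell^2\}$. Being abelian and transitive, $N$ is regular. Thus $G_1=N\rtimes(G_1)_\sigma$, and the map of curves is an isogeny quotient of degree $|N|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Z$ be a smooth projective model of $\Omega\bar k$ over $\bar k$ on which $\bar A:=\Gal(\Omega\bar k/K)$ acts semilinearly. The surfaces $Z/G$ and $Z/G_\sigma$ are rational. By Lemma~\ref{groups} and Theorem~\ref{geom}, $Z$ is not of general type. Let $N\le G$ be a minimal normal subgroup of $A$.

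We go through the Enriques classification. By Galois descent, an $\bar A$-stable fibration of $Z$ in curves of genus at most one gives an invariant pencil, and then Lemma~\ref{pencil} finishes the proof. If $Z$ has Kodaira dimension one, the Iitaka fibration is such a fibration. If $Z$ is bielliptic or irrational ruled, so is the Albanese fibration.

In the other cases of Kodaira dimension zero we may take $Z$ minimal. A finite group of automorphisms of a K3 surface acts faithfully on a lattice of rank $22$, so it has bounded order. The same bound holds for Enriques surfaces, by passing to the K3 cover. Since $|G|>C$, enlarging $C$ excludes both.

Suppose that $Z$ is an abelian surface. The quotient of $G$ by its translations embeds in $\operatorname{GL}_4(\Z)$ and so has bounded order. For large $C$, the group $N$ therefore consists of translations. It is regular, and $\phi$ has type (III). Moreover $N$ is an irreducible $\bar A$-submodule of the four-dimensional $\F_\ell$-space of $\ell$-torsion translations. An $\bar A$-invariant ample class gives an alternating form on the Tate module which $\bar A$ preserves up to units. Divide by a power of $\ell$ so that the form is nonzero modulo $\ell$. If its radical modulo $\ell$ has dimension two, then every three-dimensional subspace meets the radical. If the radical is zero, then every three-dimensional subspace contains its orthogonal complement. In neither case is a three-dimensional submodule irreducible, so $n\ne\ell^3$.

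It remains to treat rational $Z$. By the equivariant minimal model program for surfaces (see \cite[\S2.2]{KM} and \cite{DI}), we may assume that $Z$ has an $\bar A$-stable conic bundle or is a del Pezzo surface of invariant Picard rank one. A conic bundle gives an invariant pencil. Del Pezzo surfaces of degree at most five have automorphism groups of bounded order. So we may assume that $Z$ is $\PP^2$, $\PP^1\times\PP^1$, or the del Pezzo surface of degree six. Then $\Aut^0(Z)$ is $\operatorname{PGL}_3$, $\operatorname{PGL}_2^2$ or $\mathbb G_m^2$, and has index at most $12$ in $\Aut(Z)$. Hence $N\le\Aut^0(Z)$.

The nonabelian finite simple subgroups of these three groups have bounded order, so $N$ is an elementary abelian $\ell$-group with $\ell>C$. It is diagonalizable, and its centralizer in $\Aut^0(Z)$ is a maximal torus, $\operatorname{GL}_2$, or $\mathbb G_m\times\operatorname{PGL}_2$. This centralizer is normalized by $\bar A$. In the last two cases, the orbits of its one-dimensional centre give an invariant pencil. In the first case, its open orbit is a $G$-stable two-dimensional torus on which the regular subgroup $N$ acts by translations. Then $\phi$ has type (III) and $n\in\{\ell,\ell^2\}$.
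\end{proof}

\begin{remark}
Exceptionality and the classification of finite simple groups were used only when $N$ is nonabelian. Without either, the conclusion of Theorem~\ref{main} holds whenever $A$ is a primitive affine group of degree $\ell^t$ with $\ell>C$.
\end{remark}

\section{Proofs of Corollaries~\ref{pp}, \ref{schur} and \ref{prime}}

The first two corollaries rest on the following standard facts.

\begin{lemma}\label{factor}
Let $k$ have characteristic zero.
\begin{enumerate}
\item An exceptional map of degree greater than one between geometrically rational surfaces over $k$ is a composition of indecomposable exceptional maps between such surfaces.
\item If $k$ is an ultraproduct of finite fields, then a polynomial bijection of $k^2$ is dominant and exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $xG$ be a coset as in the definition of exceptionality. An intermediate field corresponds to a system of blocks. As in Lemma~\ref{simple}, each element of $xG$ fixes exactly one block, and so it fixes exactly one point of any block which it stabilizes. Hence both factors of the map are exceptional. The intermediate surface is geometrically rational by Castelnuovo's theorem, and we induct on the degree.

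For (2), the map is dominant because $k^2$ is Zariski dense. By \cite{Ax}, the absolute Galois group of $k$ is procyclic, and each geometrically integral $k$-variety has a dense set of $k$-points. Let $xG$ generate $A/G$. An $A$-stable $G$-orbit of pairs of distinct points would give a geometrically integral component of the fibre square other than the diagonal, contradicting injectivity. Thus, on $xG$, both the number of fixed points and its square have average one. So that number is always one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pp}]
Suppose that for some $d$ there is a sequence of counterexamples whose characteristics tend to infinity. A nonprincipal ultraproduct of them is a polynomial bijection of $k^2$, where $k$ has characteristic zero. Lemma~\ref{factor} and Theorem~\ref{main} give a factorization of the required kind over $k$. This factorization, and the identification of its standard factors, involve only finitely many varieties, maps and finite group actions over $k$ and a finite extension of $k$. By spreading out and \L o\'s's theorem, they specialize to the same kind of data for almost all members of the sequence. This is a contradiction.
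\end{proof}

\begin{proof}[Proof of Corollary~\ref{schur}]
By Lemma~\ref{factor}(2), the map is exceptional over a nonprincipal ultraproduct $k$ of the fields $\F_p$ in question. Extending scalars from $\Q$ to $k$ preserves $G$ and replaces $A$ by a subgroup. So the map is exceptional over $\Q$, and Lemma~\ref{factor}(1) and Theorem~\ref{main} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{prime}]
We have $G=N\rtimes G_\sigma$ with $|N|=\ell$. The group $G_\sigma$ acts faithfully on $N$, so it is cyclic, say of order $r$. In types (I) and (III) it acts on $N$ through the linear parts of its action on $T$. It therefore embeds in $\operatorname{GL}_4(\Z)$, whose elements of finite order have the listed orders.

In type (II) we use the notation of Lemma~\ref{pencil}. If $\Omega/\Omega_0$ has genus zero, then $G$ permutes the two fixed points of $N$ on the geometric generic fibre and fixes the $\ell$-th roots of unity, so it acts on $N$ by $\pm1$. If the genus is one, then the Jacobian together with its subgroup $N$ defines a point of the modular curve $X_0(\ell)$ over the rational function field $E\bar k$. Since $X_0(\ell)$ has positive genus for $\ell>13$, this point is constant. So the Jacobian is isotrivial, and $G$ acts on $N$ through automorphisms of an elliptic curve. Thus $r\in\{1,2,3,4,6\}$.
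\end{proof}

\section{The polynomials of \cite{Z}, and other examples}

The polynomials in \cite[Thms.~1.1 and 1.2]{Z} have the form $F(x,x^Q)$, where $F$ is homogeneous of degree $n+2k$ in the notation used there. The associated self-map of the plane acts on the pencil of lines through the origin by a R\'edei function of degree $n$. It is the composition of the pullback of this function, which has type (I), with an $(n+2k)$-th power map along the lines, which has type (II). The coprimality conditions on $n$ and $n+2k$ in those theorems correspond to these two factors. Type (II) also contains the permutations $(u,v)\mapsto(u,D_\ell(v,h(u)))$ of $\F_Q^2$, where $D_\ell$ is the Dickson polynomial, $\ell\nmid Q^2-1$, and $h\in\F_Q[u]$ is arbitrary.

The two-variable maps of \cite{LW,K} are induced by the $\ell$-th power map on a two-dimensional torus modulo a Weyl group. They have type (III) and degree $\ell^2$.

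The degree $\ell^4$ occurs as well. Let $T$ be the Jacobian of $y^2=x^5+1$, with its action of $\Z[\zeta_5]$, and let $H=\langle\zeta_5\rangle$. The quotient $T/H$ has irregularity zero and a noncanonical singularity of type $\frac15(1,2)$. Its plurigenera therefore vanish, so it is rational over some number field $k$ containing $\zeta_5$. For a prime $\ell\equiv\pm2\pmod5$ we have $T[\ell]\cong\F_{\ell^4}$. Multiplication by $\ell$ induces a self-map of $T/H$ whose group $G=\F_{\ell^4}\rtimes H$ is primitive. The absolute Galois group of $k$ acts on $T[\ell]$ by scalars in $\F_{\ell^4}^*$, and for large $\ell$ the Weil pairing shows that some such scalar $b$ lies outside $H$. The corresponding coset consists of the maps $v\mapsto b\zeta v+v_0$ with $\zeta\in H$, each of which has exactly one fixed point. So the map is exceptional.

Finally, \cite{GMS} exhibits an indecomposable exceptional rational function $f$ of degree $28$ with $G=\operatorname{PSL}_2(8)$. The map $(u,v)\mapsto(f(u),v)$ shows that Theorem~\ref{main} needs some restriction on the degree.

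\end{document}
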